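\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\ba{{\mathbf a}}
\def\bb{{\mathbf b}}
\def\fa{{\mathfrak a}}
\def\fp{{\mathfrak p}}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}
\def\Gal{\operatorname{Gal}}
\def\GL{\operatorname{GL}}
\def\Ind{\operatorname{Ind}}
\def\diag{\operatorname{diag}}
\def\ev{\operatorname{ev}}
\def\im{\operatorname{im}}
\def\dd{{\rm d}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
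\numberwithin{equation}{section}

\begin{document}
\title[Automorphisms of tame fundamental groups]{Automorphisms of genus-$0$ tame fundamental groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every automorphism of the geometric tame fundamental group of a hyperbolic curve of genus $0$ in characteristic $p$ comes, up to conjugation, from an automorphism of the curve as a scheme. The punctures are allowed to be transcendental. It follows that the absolute Galois group of any finitely generated field of characteristic $p$ surjects onto the group of puncture-preserving outer automorphisms of one such fundamental group. This answers the characteristic-$p$ analogue of Ihara's question. The proof rests on a family of explicit nonabelian covers, whose Hasse--Witt invariants detect algebraic relations among the moduli of other covers.
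\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the problem of describing an absolute Galois group by means of the symmetries of a geometric fundamental group. Specifically, let $K$ be a finitely generated field of characteristic $p>0$, and choose a finite set $S\subset\PP^1(K)$ which contains $0,1,\infty$ and whose finite elements generate $K$. The basic example is $K=\FF_p(t)$ and $S=\{0,1,\infty,t\}$. We write $\Pi_S$ for the tame fundamental group of $\PP^1_{\bar K}\smallsetminus S$, which is a finitely generated profinite group. We write $\Out^\sharp(\Pi_S)$ for the group of its outer automorphisms which preserve the conjugacy class of inertia groups at each point of $S$. The absolute Galois group $G_K=\Aut(\bar K/K)$ maps naturally to $\Out^\sharp(\Pi_S)$.

In characteristic $0$ the fundamental group is free, and the corresponding map is far from surjective. One therefore imposes further conditions on the automorphisms. For $K=\QQ$ this leads to the Grothendieck--Teichm\"uller group, and to Ihara's question whether all of its elements come from $G_\QQ$ (see \cite{ih}). That question is open. Pop \cite{po} has shown that one obtains exactly the Galois group by requiring compatibility with a sufficiently large category of varieties. We prove that in characteristic $p$ a single curve suffices, and that no further conditions are needed.

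\begin{thm}\label{thm:main}
For all $K$ and $S$ as above, the map
\[
G_K\longrightarrow\Out^\sharp(\Pi_S)
\]
is surjective.
\end{thm}

This is a special case of a statement about arbitrary isomorphisms.

\begin{thm}\label{thm:isom}
For $i=1,2$, let $k_i$ be an algebraically closed field of characteristic $p$, and let $S_i\subset\PP^1(k_i)$ be a finite set containing $0,1,\infty$. Suppose that $k_i$ is algebraic over the field generated by $S_i$. Then every isomorphism $\Pi_{S_1}\to\Pi_{S_2}$ of profinite groups is induced, up to conjugation, by an isomorphism of schemes $\PP^1_{k_1}\smallsetminus S_1\to\PP^1_{k_2}\smallsetminus S_2$.
\end{thm}

The hypothesis on $k_i$ is only a normalization, since $\Pi_{S_i}$ does not change when the algebraically closed base field is enlarged. Both theorems are existence statements, and we do not study the kernel of the map in Theorem \ref{thm:main}.

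The anabelian theorems of Tamagawa \cite{ta1} and Stix \cite{st} apply to isomorphisms which are assumed to be compatible with a Galois action. Without this assumption, Tamagawa conjectured that the isomorphism class of the group determines the curve (\cite{ta2}, Conjecture 2.2). In \cite{ta3} he proved this for curves of genus $0$ over $\bar\FF_p$. His theorem was extended to open homomorphisms by Hu, Yang and Zong \cite{hyz}, and to stable curves by Yang \cite{ya}. These results require one of the two curves to be defined over $\bar\FF_p$. They recover the position of the punctures from solvable covers, and do not identify the given isomorphism of groups. Theorem \ref{thm:isom} implies the genus-$0$ case of Tamagawa's conjecture, but to prove it we have to control the effect of an isomorphism on every tame cover, including those whose moduli are transcendental.

As in \cite{ta3}, the group-theoretic invariants we use are Hasse--Witt invariants, and we first pass to a cover having many punctures defined over a finite field $\FF_q$. We then construct {\em test representations} $\tau$, of arbitrary rank, which are ramified only at these punctures and depend on a collection of idempotent matrices. They have two properties. First, $\tau$ is determined by its local monodromy and the Hasse--Witt invariants of its twists by characters, so it is respected by isomorphisms of fundamental groups. Second, if $\rho$ is an ordinary representation, then the invariants of the twists of $\rho\otimes\tau$ decide the vanishing of $\det\sum_w c_w\otimes\Theta_w$. Here the $\Theta_w$ are matrices built from the Cartier operator of $\rho$, and the $c_w$ are arbitrary matrices over $\FF_q$. We show that this information determines $\rho$ up to an automorphism of the base field.

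Sections \ref{sec:cartier} and \ref{sec:algebra} contain the background we need on the Cartier operator and on matrices. In Section \ref{sec:test} we construct the test representations and establish the first property. The second property is the subject of Section \ref{sec:ordinary}, where we also pass from ordinary representations to arbitrary covers by means of Raynaud's theta divisor \cite{ra}. In Section \ref{sec:proof} we combine this with Tamagawa's reconstruction of inertia groups to obtain Theorems \ref{thm:main} and \ref{thm:isom}.

\section{The Cartier operator}\label{sec:cartier}

In this section, we introduce the Hasse--Witt invariant of a representation and explain how to compute it. The corresponding computation for characters is well known; see \cite{bo} and \cite{ta3}.

From now on, $k$ is an algebraically closed field of infinite transcendence degree over $\FF_p$, and $x$ is a coordinate on $\PP^1_k$. We put $d=17$. We let $q$ be a power of $p$, to be specified in Section \ref{sec:test}, and put $S_0=\FF_q^\ast$. Let $T\subset\PP^1(k)$ be a finite set disjoint from $S_0$, and write $\Pi=\Pi_{S_0\cup T}=\Gal(\cK/k(x))$. The groups $\Pi_{S_0}$ and $\Pi_T$ are quotients of $\Pi$. All representations have finite image. A matrix over $\cK$ is a {\em unit} at a point if it and its inverse are integral at the places above that point. Since all covers are tame, the regularity of a differential form may be tested on any finite cover on which it is defined.

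For a power $r$ of $p$, we write $A^{(r)}$ for the entrywise $r$th power of a matrix $A$, and $C_r$ for the corresponding power of the Cartier operator. Thus $C_r(g^r\eta)=gC_r(\eta)$, and in terms of a local parameter $t$ we have $C_r(\sum a_it^i\,\dd t/t)=\sum a_{ri}^{1/r}t^i\,\dd t/t$. The {\em stable rank} of a $Q^{-1}$-linear endomorphism of a finite-dimensional $k$-vector space is the rank of its high iterates. It equals the $\FF_Q$-dimension of the space of fixed vectors.

\begin{defn}
Let $V$ be a representation of $\Pi$ over $\FF_Q\subset k$. We define $h(V)$ as the $\FF_Q$-dimension of the space of those $\xi\in(\Omega_{\cK}\otimes_{\FF_Q}V)^\Pi$ which are regular away from $S_0$ and satisfy $C_Q\xi=\xi$.
\end{defn}

This number depends only on $\Pi$, $V$ and the inertia groups $I_s$.

\begin{lem}\label{lem:group}
We have
\[
h(V)=\dim H^1(\Pi,V^\vee)-\dim (V^\vee)^\Pi+\sum_{s\in S_0}\dim (V^\vee)^{I_s}.
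\]
\end{lem}

\begin{proof}
Let $f:Y\to\PP^1$ be a $\Gamma$-Galois cover on which $V$ becomes trivial, and let $D$ be the reduced preimage of $S_0$. A form fixed by $C_Q$ has at most simple poles, so $h(V)$ is the stable rank of $C_Q$ on the global sections of $(f_*\Omega_Y(D)\otimes V)^\Gamma$. Since $f$ is tame, this bundle is Serre dual to $\cM=(f_*\cO_Y(-D)\otimes V^\vee)^\Gamma$, and $C_Q$ is dual to the $Q$-power Frobenius $F$. The Artin--Schreier sequence gives $h(V)=\dim H^1(\PP^1,\cF)$, where $\cF$ is the kernel of $1-F$ on $\cM$ in the \'etale topology. Let $j$ be the inclusion of the complement of $S_0\cup T$. Then $\cF$ is the subsheaf of $j_*V^\vee$ obtained by replacing the stalks at $S_0$ by zero. We have $H^0(\cF)=0$ and $H^1(j_*V^\vee)=H^1(\Pi,V^\vee)$, and the formula follows from the long exact sequence.
\end{proof}

Now let $\rho$ be a representation of $\Pi_T$ over $\FF_p$. For a $k$-subrepresentation $V\subset k\otimes\rho$, let $\Omega(V)$ be the vector bundle on $\PP^1$ of regular invariant elements of $\Omega_\cK\otimes_kV$. Its Serre dual pulls back to a subsheaf of a trivial bundle, and has degree equal to minus the sum of the local exponents, taken in $[0,1)$. Hence $\Omega(V)$ is a sum of line bundles of degree at least $-2$. Its degree depends only on the local monodromy and is at most $(|T|-2)\dim V$. We put
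\[
W_D(V)=H^0(\PP^1,\Omega(V)(D\infty)),\qquad W(V)=W_d(V),
\]
and we write $W(\rho)$ for $W(k\otimes\rho)$. For $a\in S_0$ we choose a place above $a$, and obtain a surjection $\ev_a:W(V)\to V$ by evaluating $\eta/\dd x$ there. If $u$ is a polynomial, then
\begin{equation}\label{eq:ev}
\ev_a\bigl(C_r((x-a)^{r-1}u\eta)\bigr)=\bigl(u(a)\ev_a(\eta)\bigr)^{(1/r)}.
\end{equation}

We call $\rho$ {\em ordinary} if $C_p$ is bijective on $W_0(\rho)$. For instance, the trivial representation is ordinary. For a polynomial $P$ of degree $d$ with roots in $S_0$, we consider the endomorphism
\[
C_{r,P}=C_r\circ P^{r-1}=P\circ C_r\circ P^{-1}
\]
of $W(\rho)$.

\begin{lem}\label{lem:ordinary}
The representation $\rho$ is ordinary if and only if $h(\rho)=\dim W_{q-1}(\rho)$. If it is ordinary, we have the following.
\begin{itemize}
\item[(a)] If $P$ is squarefree, then $C_{r,P}$ is bijective.
\item[(b)] Suppose that $P$ has a double root $a$ and that its other roots are simple. Then the image of $C_{r,P}$ is $\ker\ev_a$, and its kernel is complementary to its image.
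\end{itemize}
\end{lem}

\begin{proof}
The Cartier operator takes $p$th roots of residues. Therefore, for any subset $B\subset S_0$, it is bijective on $H^0(\Omega(\rho)(B))$ if and only if $\rho$ is ordinary. This gives the first assertion and (a). In (b), let $B$ be the set of roots of $P$. Then $C_r$ maps $P^{-1}W(\rho)=H^0(\Omega(\rho)(B+a))$ into the subspace $H^0(\Omega(\rho)(B))=P^{-1}\ker\ev_a$, on which it is bijective.
\end{proof}

We describe representations of $\Pi_{S_0}$ by their Frobenius matrices, as in \cite{ls}. A {\em fundamental matrix} for $\tau:\Pi_{S_0}\to\GL_m(\FF_Q)$ is a matrix $\Psi\in\GL_m(\cK)$ such that $\gamma(\Psi)=\Psi\tau(\gamma)$ for all $\gamma$. It satisfies
\begin{equation}\label{eq:lang}
\Psi^{(Q)}=G\Psi
\end{equation}
for some $G\in\GL_m(k(x))$. Conversely, for any such $G$, equation \eqref{eq:lang} has an invertible solution over the separable closure of $k(x)$. The solution defines a Galois representation, which is unramified wherever $G$ is a unit. We call $G$ {\em admissible} if it is a polynomial matrix which vanishes at every point of $S_0$ and is a unit at all other finite points, and if $x^{-d(Q-1)}G$ is a unit at $\infty$.

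\begin{lem}\label{lem:compute}
If $G$ is admissible, then $h(\rho\otimes\tau)$ is the stable rank of $C_Q\circ G$ on $k^m\otimes W(\rho)$.
\end{lem}

\begin{proof}
The map $\xi\mapsto\eta=\Psi\xi$ identifies invariant forms with values in $\rho\otimes\tau$ with columns of invariant forms with values in $\rho$. We have $C_Q(G\eta)=\Psi C_Q(\xi)$. By \eqref{eq:lang}, $\Psi$ is a unit at the finite points outside $S_0$, the matrix $x^{-d}\Psi$ is a unit at $\infty$, and $\Psi$ vanishes above $S_0$. A fixed $\xi$ has at most simple poles, so the corresponding $\eta$ is regular above $S_0$. Hence $\xi$ is regular away from $S_0$ if and only if $\eta\in k^m\otimes W(\rho)$.
\end{proof}

If $\theta\in k(x)$ has divisor supported on $S_0$, then replacing $G$ by $\theta G$ replaces $\Psi$ by $\theta^{1/(Q-1)}\Psi$, and so twists $\tau$ by a character of $\Pi_{S_0}$.

Our matrices $G$ will be given in factored form. A {\em word} is a sequence of {\em letters} $(r_i,g_i)$, for $0\le i<L$, where $r_i$ is a power of $q$ and $g_i$ is a polynomial matrix. We put $Q=\prod r_i$, and define $G=g_0^{(Q/r_0)}g_1^{(Q/r_0r_1)}\cdots g_{L-1}$, so that
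\[
C_Q\circ G=(C_{r_0}\circ g_0)\circ\cdots\circ(C_{r_{L-1}}\circ g_{L-1}).
\]
Equation \eqref{eq:lang} then becomes $\Psi_i^{(r_i)}=g_i\Psi_{i+1}$, with $\Psi_0=\Psi_L=\Psi$. We call the word admissible if $G$ is.

\section{Linear algebra}\label{sec:algebra}

Hasse--Witt invariants will tell us only which of certain matrices are singular. The two lemmas of this section show how much can be recovered from such information.

\begin{lem}\label{lem:ideal}
Let $\cA$ be a finitely generated $\FF_q$-algebra, $\fa\subset\cA$ a two-sided ideal, and $\vartheta:\cA\to M_n(k)$ an $\FF_q$-algebra homomorphism. If $\vartheta(z)$ is singular for all $z\in\fa$, then $\fa$ annihilates a composition factor of the $k\otimes\cA$-module $k^n$.
\end{lem}

\begin{proof}
Suppose not. Then the $k$-span of $\vartheta(\fa)$ lies in no maximal ideal of the algebra spanned by $\vartheta(\cA)$, so $1=\sum c_i\vartheta(z_i)$ with $c_i\in k$ and $z_i\in\fa$. The $c_i$ and the entries of $\vartheta(\cA)$ lie in a finitely generated $\FF_q$-algebra, and we reduce modulo one of its maximal ideals. The image of $\cA$ is then a finite ring of matrices, with radical $\mathfrak r$, say. The image $\bar\fa$ of $\fa$ contains an element $\varepsilon$ with $(1-\varepsilon)\bar\fa\subset\mathfrak r$. Since $1$ is in the span of $\bar\fa$, the matrix $1-\varepsilon$ is in the span of $\mathfrak r$, and is therefore nilpotent. So $\varepsilon$ is invertible, although it is the reduction of a singular matrix.
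\end{proof}

Let $\Theta=(\Theta_w)$ be a finite family in $M_n(k)$, with $n\geq 1$. For a family $c=(c_w)$ in $M_r(\FF_q)$ with the same index set, we put
\[
\Delta(c,\Theta)=\det\sum_wc_w\otimes\Theta_w,
\]
and we call $r$ the {\em size} of $c$.

\begin{lem}\label{lem:pencil}
Let $\Theta,\Theta'$ be two such families. Suppose that $\Delta(c^0,\Theta)\ne0$ for some $c^0$ of size $r_0$. Suppose also that for all $c$ of size divisible by $r_0$, we have $\Delta(c,\Theta)=0$ if and only if $\Delta(c,\Theta')=0$. Then there are $\sigma\in\Aut(k/\FF_q)$, rows $\phi,\phi'$ and columns $v,v'$ such that
\[
\phi\,\sigma(\Theta_w)\,v=\phi'\,\Theta'_w\,v'\qquad\text{for all }w,
\]
and such that these numbers are not all zero.
\end{lem}

\begin{proof}
Put $A=\sum c^0_w\otimes\Theta_w$. Let $\cA$ be the free $\FF_q$-algebra on variables $X_{wij}$, for $1\le i,j\le r_0$, and define $\vartheta(X_{wij})=A^{-1}(E_{ij}\otimes\Theta_w)$, where the $E_{ij}$ are the matrix units. Define $\vartheta'$ in the same way from $\Theta'$. Both maps send $\sum(c^0_w)_{ij}X_{wij}$ to $1$.

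Let $z\in\cA$. By Higman's linearization \cite{hi}, elementary operations transform $\diag(z,1,\ldots,1)$, for a suitable number of ones, into a matrix whose entries have degree at most $1$. It follows that $\det\vartheta(z)$ and $\det\vartheta'(z)$ are nonzero multiples of $\Delta(c,\Theta)$ and $\Delta(c,\Theta')$, for one and the same $c$ of size divisible by $r_0$. Thus $\vartheta(z)$ is singular if and only if $\vartheta'(z)$ is.

Among the annihilators in $\cA$ of the composition factors of $\vartheta$ and $\vartheta'$, choose a maximal one, say $\fp$. By Lemma \ref{lem:ideal}, it is the annihilator of a composition factor of each. The ring $\cA/\fp$ embeds in a matrix algebra over $k$ and spans it, so it is a prime ring satisfying a polynomial identity. By Posner's theorem (\cite{ro}, Section 1.7), it becomes a central simple algebra over the fraction field $Z$ of its center. The two composition factors give two embeddings of $Z$ in $k$, and each factor is the unique simple module for the corresponding extension of scalars. As $Z$ has finite transcendence degree, the embeddings differ by some $\sigma\in\Aut(k/\FF_q)$.

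So $\sigma\vartheta$ and $\vartheta'$ have a common composition factor. A diagonal entry of this factor gives an identity $\phi_0\,\sigma\vartheta(z)\,v_0=\phi_0'\,\vartheta'(z)\,v_0'$ for $z\in\cA$, in which both sides are $1$ for $z=1$. They are therefore nonzero for some $X_{wij}$. Fixing these $i,j$ and letting $w$ vary, we obtain the assertion.
\end{proof}

\section{The test representations}\label{sec:test}

In this section, we construct the test representations, and show that they can be recognized group-theoretically.

We begin by fixing some constants, which depend only on $p$. Choose six distinct points $s_\lambda,s'_\lambda\in\bar\FF_p^\ast$, for $\lambda=1,2,3$, and let $\Phi$ be the monic polynomial with these roots. Put $\cL_D=k+\Phi\,k[x]_{\le D-6}$. The products of $j$ elements of $\cL_d$ span $\cL_{dj}$, and since $(p-1)!$ is invertible, the $(p-1)$st powers of the elements of any Zariski dense subset of $\cL_d$ span $\cL_{d(p-1)}$. We may therefore choose a finite set $\cP\subset 1+\Phi\,\bar\FF_p[x]$ of polynomials of degree $d$, each with distinct nonzero roots, whose $(p-1)$st powers span $\cL_{d(p-1)}$.

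Choose further pairs of points $s_\lambda,s'_\lambda\in\bar\FF_p^\ast$, for $4\le\lambda\le\Lambda$, which include all roots of the elements of $\cP$. Finally, choose $b_0,\ldots,b_d\in\bar\FF_p^\ast$. We take all of these points to be distinct. We assume from now on that they lie in $\FF_q$, and that $q\ge400$.

For $w=(P_1,\ldots,P_l)\in\cP^l$, we put $g_w=\prod_iP_i^{(p-1)p^{l-i}}$ and
\[
T_w=C_{p^l}\circ g_w=C_{p,P_1}\circ\cdots\circ C_{p,P_l}.
\]

\begin{lem}\label{lem:span}
The $g_w$ for $w\in\cP^l$ span $\cL_{d(p^l-1)}$.
\end{lem}

\begin{proof}
The case $l=1$ holds by construction. Assume the statement for $l$, and put $r=p^l$ and $D=d(r-1)-6$. The span for $l+1$ lies in $\cL_{d(pr-1)}$. It contains $1$ and $\Phi\,k[x]_{\le D}$, as well as $\Phi^{r+1}x^{ri}k[x]_{\le D}$ for $0\le i\le d(p-1)-6$. Because $d=17$, we have $D\ge6r-1$. So these spaces add up to $k+\Phi\,k[x]_{\le D+rd(p-1)}=\cL_{d(pr-1)}$.
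\end{proof}

Let $e_1,e_2\in M_m(\FF_q)$ be arbitrary idempotents, and let $e_3\in M_m(\FF_q)$ be an idempotent of rank $1$ with no zero entry. For each $\lambda$ we define a decomposition $1=e_{\lambda1}+\cdots+e_{\lambda J_\lambda}$ into orthogonal idempotents. For $\lambda\le3$ it is $e_\lambda+(1-e_\lambda)$, and for $\lambda\ge4$ it is $E_{11}+\cdots+E_{mm}$. Thanks to $e_3$, the $e_{\lambda j}$ generate the algebra $M_m(\FF_q)$.

Put $R=(x-b_1)\cdots(x-b_{d-1})$. The {\em resting letter} is $(q,(R\cdot(x-b_d))^{q-1})$. For $1\le j<J_\lambda$, the {\em letter $[\lambda,j]$} is $(q,g)$, where
\[
g=R^{q-1}\bigl((x-s_\lambda)^{q-1}e_{\lambda j}+(x-s'_\lambda)^{q-1}(1-e_{\lambda j})\bigr).
\]
A {\em round} consists of the resting letter, followed by the letters $[\lambda,1],\ldots,[\lambda,J_\lambda-1]$ for $\lambda=\Lambda,\ldots,1$ in turn. In particular, a round ends with $[1,1]$.

\begin{defn}\label{def:test}
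Suppose that $p^l$ is a power of $q$, and let $w_1,\ldots,w_m\in\cP^l$. A {\em test word} consists of the following parts, in this order.
\begin{itemize}
\item[(i)] A fixed sequence of scalar letters $(q,P^{q-1})$, where each $P$ is monic and squarefree of degree $d$, and the union of their sets of roots is $S_0$.
\item[(ii)] A positive number of rounds.
\item[(iii)] The letter $(p^l,\diag(g_{w_1},\ldots,g_{w_m}))$.
\item[(iv)] The letter $[2,1]$.
\item[(v)] The letter in (iii) once more.
\end{itemize}
\end{defn}

A test word is admissible. To describe it locally, we attach the $\lambda$th decomposition to the points $s_\lambda$ and $s'_\lambda$, and the trivial decomposition to the other points of $S_0$. Fix $s\in S_0$ and put $t=x-s$. A {\em weight} $\ba$ at $s$ assigns a rational number to each summand of the decomposition at $s$, and $t^{\ba}$ denotes the corresponding matrix. Every letter has the form
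\begin{equation}\label{eq:local}
g_i=t^{\bb_i}u_i,\qquad u_i\in\GL_m(k[[t]]),
\end{equation}
where $\bb_i$ is a weight with integer values in $[0,r_i-1]$, and $u_i(s)$ commutes with the decomposition at $s$. Indeed, either $g_i$ commutes with this decomposition, or $g_i(s)=1$. This holds for the letters $[\lambda,j]$ because their values are $(q-1)$st powers, and for (iii) and (v) because $g_w\equiv1\pmod\Phi$.

We read the indices modulo the length of the word, and define weights
\[
\ba_i=\frac{\bb_i}{r_i}+\frac{\bb_{i+1}}{r_ir_{i+1}}+\cdots.
\]
Their values lie in $\frac1{Q-1}\ZZ$, and by (i) they lie in the interval $(0,1]$.

\begin{lem}\label{lem:tame}
A test word defines a representation $\tau$ of $\Pi_{S_0}$. At each $s\in S_0$, the matrix $t^{-\ba_0}\Psi$ lies in $\GL_m(k[[t^{1/(Q-1)}]])$.
\end{lem}

\begin{proof}
We have $r_i\ba_i=\bb_i+\ba_{i+1}$, and therefore
\begin{equation}\label{eq:step}
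(t^{-\ba_i}\Psi_i)^{(r_i)}=(t^{-\ba_{i+1}}u_it^{\ba_{i+1}})\,(t^{-\ba_{i+1}}\Psi_{i+1}).
\end{equation}
The first factor on the right is a unit, since $u_i(s)$ commutes with the decomposition and the values of $\ba_{i+1}$ differ by less than $1$. Hence $t^{-\ba_0}\Psi$ satisfies an equation of the form \eqref{eq:lang} whose matrix lies in $\GL_m(k[[t^{1/(Q-1)}]])$. Such an equation is finite \'etale, so its invertible solutions lie in the same group. In particular the representation is tame at $s$. It is unramified outside $S_0$ by admissibility.
\end{proof}

We call $\tau$ a {\em test representation}. The eigenvalues of inertia at $s$ are those of its action on $t^{\ba_0}$. We next show that any representation with the same local monodromy is given by a word that begins in the same way.

\begin{lem}\label{lem:normal}
Let $\tau$ be a test representation. Let $\tau':\Pi_{S_0}\to\GL_m(\FF_Q)$ be isomorphic to $\tau$ on every inertia group. Then there are decompositions $(e'_{\lambda j})$ in $M_m(k)$ and a fundamental matrix $\Psi'$ for $\tau'$ with the following properties.
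\begin{itemize}
\item[(a)] At each $s\in S_0$, the matrix $t^{-\ba'_0}\Psi'$ is a unit. Here $\ba'_0$ takes the same values as $\ba_0$, on the primed decomposition.
\item[(b)] The matrix $\Psi'$ comes from an admissible word, which consists of parts (i) and (ii) of the test word followed by one further letter. In the $i$th letter, $e_{\lambda j}$ is replaced by $(e'_{\lambda j})^{(q^{i+1})}$.
\end{itemize}
\end{lem}

\begin{proof}
Consider the $k(x)$-vector space of rows $v\in\cK^m$ with $\gamma(v)=v\tau'(\gamma)$. For $a\in\PP^1(k)$, let $\nu_a(v)$ be the least valuation of an entry of $v$ at a place above $a$, normalized so that a parameter at $a$ has valuation $1$. It does not depend on the place, and the product formula gives
\begin{equation}\label{eq:product}
\sum_a\nu_a(v)\le0\qquad\text{for }v\ne0.
\end{equation}
Let $\cM$ be the vector bundle defined by $\nu_a>0$ for $a\in S_0$ and $\nu_a\ge0$ elsewhere. Its completion at $s\in S_0$ has a basis given by the rows of $t^{\ba_0}c$, for some $c\in\GL_m(k)$. Hence $\deg\cM=-(\deg\det G)/(Q-1)=-md$. At the $d$ roots of the first letter, all values of $\ba_0$ are at least $1-1/q$. As $q>d$, it follows from \eqref{eq:product} that $\cM((d-1)\infty)$ has no nonzero section. So $\cM\simeq\cO(-d)^m$.

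Let the rows of $\Psi'$ be a basis of $H^0(\cM(d\infty))$. Then $\Psi'$ is a unit at the finite points outside $S_0$, and $x^{-d}\Psi'$ is a unit at $\infty$. At $s\in S_0$ we have $\Psi'=ut^{\ba_0}c$ with $u\in\GL_m(k[[t]])$. Thus (a) holds at $s$ for the decomposition conjugated by $u(s)$. It then holds for any decomposition which splits the same filtration on constant rows $v$, namely the filtration by $\nu_s(v\Psi')$.

For each $\lambda$, choose a basis of constant rows which is adapted to the filtrations at both $s_\lambda$ and $s'_\lambda$, and use it to choose the decompositions at these two points. Each basis row then lies in a summand $j$ at $s_\lambda$ and a summand $j'$ at $s'_\lambda$. We claim that always $j=j'$, so that we obtain a single decomposition $(e'_{\lambda j})$.

We treat the $\lambda$ in the order in which they occur in a round. We may assume that $M=J_\lambda-1$ is positive. Let $i$ be the position of $[\lambda,1]$ in the first round. By induction, the letters $g'_0,\ldots,g'_{i-1}$ described in (b) are defined. Put $\Psi'_0=\Psi'$ and $\Psi'_{n+1}=(g'_n)^{-1}(\Psi'_n)^{(q)}$ for $n<i$. The $g'_n$ have the form \eqref{eq:local}, because their unit parts take the value $1$ at every pair other than their own. So \eqref{eq:step} shows that $t^{-\ba'_i}\Psi'_i$ is a unit at each $s$, where the decompositions are now raised entrywise to the power $q^i$.

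Each label occurs equally often at $s_\lambda$ and at $s'_\lambda$. If the claim fails, there is therefore a basis row $v$ with $j<j'$. The row $v^{(q^i)}\Psi'_i$ has valuation at least $-d$ at $\infty$, and at least $1-q^{-M}$ at each of the $d-1$ roots of $R$. Its valuation is at least $(q-1)q^{-j}$ at $s_\lambda$, at least $1-q^{-M}-(q-1)q^{-j'}$ at $s'_\lambda$, and nonnegative elsewhere. The sum is at least
\[
(q-1)(q^{-j}-q^{-j'})-dq^{-M}\ge\bigl((q-1)^2/q-d\bigr)q^{-M}>0.
\]
This contradicts \eqref{eq:product} for the representation $(\tau')^{(q^i)}$. The claim follows, and with it (a).

We can now continue the definition of the $\Psi'_i$ through all $L_0$ letters of parts (i) and (ii). Put $r=Q/q^{L_0}$, and define $g'\in\GL_m(k(x))$ by $(\Psi'_{L_0})^{(r)}=g'\Psi'$. At $s\in S_0$, the matrix $g'$ is the product of $(t^{\ba'_{L_0}})^{(r)}$, a unit, and $t^{-\ba'_0}$. Its entries have valuation greater than $-1$, so they are regular. It is a unit at the other finite points, and $x^{-d(r-1)}g'$ is a unit at $\infty$. Taking $(r,g')$ as the last letter gives (b).
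\end{proof}

To compare the two families of idempotents, we twist by characters and apply Lemma \ref{lem:compute} with $\rho$ trivial. In this case $W_D=k[x]_{\le D-2}\,\dd x$. Let $F$ be the operator which raises coefficients to the $q$th power. For $g\in\FF_q[x]$ we may write $C_q\circ g=F^{-1}\circ M(g)$, where $M(g)$ is a matrix over $\FF_q$. Let $\cA$ be the $\FF_q$-algebra freely generated by idempotents $\varepsilon_{\lambda j}$, for $j<J_\lambda$. Replacing $e_{\lambda j}$ by $\varepsilon_{\lambda j}$, we attach a matrix over $\cA$ to each letter in part (ii), and to each of its scalar multiples which is again polynomial.

The proof of the next lemma uses the device of Ben-Or and Cleve \cite{bc} for evaluating polynomials with elementary matrices.

\begin{lem}\label{lem:program}
Let $z\in\cA$. If there are sufficiently many rounds, we may multiply the letters in part (ii) by scalar functions in such a way that the word remains admissible, $\tau$ is twisted by a character of $\Pi_{S_0}$, and the product of the matrices of these letters is the endomorphism $\diag(z,1,\ldots,1)$ of $W_d$.
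\end{lem}

\begin{proof}
An element of $W_D$ is determined by its values at $D-1$ points. So \eqref{eq:ev} shows that each letter in a round has matrix $1$ on $W_d$. After multiplication by $(x-b_0)^{q-1}$ it has matrix $1$ on the $d$-dimensional space $W_{d+1}$. Suppose that all letters in some consecutive rounds have been multiplied by $(x-b_0)^{q-1}$, and that some of them are further multiplied by functions $(x-a)/(x-b)$, with $a,b\in S_0$, while remaining polynomial. We call the resulting products in $M_d(\cA)$ {\em available}. A product of available matrices is available.

We first show that all of $\GL_d(\FF_q)$ is available. Put $B=\{b_0,\ldots,b_d\}$ and fix $b\in B$. Multiply the resting letter further by $(x-a)/(x-b)$, with $a\in S_0\smallsetminus B$. By \eqref{eq:ev}, its matrix multiplies the value at $s\in B\smallsetminus\{b\}$ by $(s-a)/(s-b)$. These matrices generate the full diagonal group for these coordinates. Otherwise, there would be multiplicative characters $\chi_s$, not all trivial, such that $\prod_s\chi_s(s-a)$ is independent of $a\in S_0\smallsetminus B$. The sum of this product over $a\in\FF_q$ would then have absolute value at least $q-2(d+2)$. Weil's bound (\cite{ln}, Theorem 5.41) says that it is at most $(d-1)\sqrt q$, which is impossible for $q\ge400$.

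The values at the points of $B$ satisfy one linear relation, all of whose coefficients are nonzero. Let $s,b,b'\in B$ be distinct. Scale the value at $s$ using $b$, and then undo the scaling using $b'$. In the coordinates indexed by $B\smallsetminus\{b'\}$, this adds a nonzero multiple of the value at $s$ to the value at $b$. We thus obtain all elementary matrices, and hence $\GL_d(\FF_q)$.

Next, multiply $[\lambda,j]$ further by $\psi=(x-b_d)/(x-b_0)$. Its matrix is $M_1\varepsilon_{\lambda j}+M_2(1-\varepsilon_{\lambda j})$. Here $M_1$ multiplies the values at $b_1,\ldots,b_{d-1},s_\lambda$ by the values of $\psi$, and $M_2$ does the same with $s'_\lambda$ in place of $s_\lambda$. So $M_2^{-1}M_1$ fixes $d-1$ independent linear forms and has determinant $\mu=\psi(s_\lambda)/\psi(s'_\lambda)\ne1$. It is therefore conjugate to $\diag(\mu,1,\ldots,1)$. Hence $\diag(1+(\mu-1)\varepsilon_{\lambda j},1,\ldots,1)$ is available, and so is its inverse, which is one of its powers. Its commutator with $1+E_{12}$ is $1+(\mu-1)\varepsilon_{\lambda j}E_{12}$. Taking products, conjugates and commutators, we find that $1+yE_{ab}$ is available for all $y\in\cA$ and $a\ne b$.

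Finally, dividing a resting letter by $x-b_d$ gives a surjection $W_{d+1}\to W_d$, and multiplying a later one by $(x-b_0)^q$ gives an injection $W_d\to W_{d+1}$. We multiply all letters in between by $(x-b_0)^{q-1}$. These changes preserve the degree of $G$. After composition with elements of $\GL_d(\FF_q)$, the two maps are the projection to and the inclusion of the first $d-1$ coordinates. Placing $(1+(z-1)E_{1d})(1+E_{d1})$ between them gives the required product.
\end{proof}

The following proposition is the goal of this section.

\begin{prop}\label{prop:rigid}
Suppose that the number of rounds in a test word is sufficiently large in terms of $e_1,e_2,e_3$. Let $\tau$ and $\tau'$ be as in Lemma \ref{lem:normal}, and suppose that $h(\tau\otimes\chi)=h(\tau'\otimes\chi)$ for all characters $\chi:\Pi_{S_0}\to\FF_Q^\ast$. Then $\tau'\simeq\tau$.
\end{prop}

\begin{proof}
Let $\fa$ be the kernel of the surjection $\cA\to M_m(\FF_q)$ given by the $e_{\lambda j}$. Consider the equations $\det z(e')=0$, for $z\in\fa$, on families $e'$ of idempotents in $M_m(k)$. By Lemma \ref{lem:ideal}, any solution has a composition factor which is a module over $k\otimes\cA/\fa=M_m(k)$. Hence every solution is conjugate to $(e_{\lambda j})$. Finitely many of the equations imply the rest, and we take enough rounds for Lemma \ref{lem:program} to apply to the corresponding elements $z$.

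Now let $e'$ and $\Psi'$ be as in Lemma \ref{lem:normal}. By Lemma \ref{lem:ordinary}.(a), all letters of the test word act bijectively on $k^m\otimes W_d$. Hence $h(\tau')=h(\tau)=m(d-1)$, and the last letter of the word for $\tau'$ also acts bijectively.

Modify both words as in Lemma \ref{lem:program}, for one of our finitely many $z$. This twists $\tau$ and $\tau'$ by the same character $\chi$. In the word for $\tau'$, the $i$th letter acts as $F^{-1}$ composed with its matrix evaluated at $(e')^{(q^{i+1})}$. So the first $L_0$ letters together act as $\diag(z(e'),1,\ldots,1)\circ F^{-L_0}$. The same holds for $\tau$ and $e$. Since $z(e)=0$, we have $h(\tau'\otimes\chi)=h(\tau\otimes\chi)<m(d-1)$, and therefore $\det z(e')=0$.

After multiplying $\Psi'$ on the left by a constant matrix, we may thus assume that $e'=e$. By Lemmas \ref{lem:tame} and \ref{lem:normal}, the matrix $\Psi^{-1}\Psi'$ is then a unit at every point, so it is constant. It intertwines $\tau$ and $\tau'$ over $k$, which implies that they are isomorphic over $\FF_Q$.
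\end{proof}

\section{Ordinary representations}\label{sec:ordinary}

In this section, we use the test representations to determine a cover up to an automorphism of $k$. We first show that the operators $T_w$ see the subrepresentations of an ordinary representation.

Let $\rho$ be a semisimple ordinary representation of $\Pi_T$ over $\FF_p$. Every subrepresentation $V\subset k\otimes\rho$ is a direct summand. It follows that $C_{r,P}$ maps $W(V^{(r)})$ bijectively onto $W(V)$ when $P$ is squarefree.

\begin{lem}\label{lem:generate}
There is an $l_0$, depending only on $p$, $\dim\rho$ and $|T|$, with the following property. For $l\ge l_0$ and $\eta\in W(\rho)$, there is a subrepresentation $V\subset k\otimes\rho$ such that $\eta\in W(V)$ and the $T_w^{-1}\eta$, for $w\in\cP^l$, span $W(V^{(p^l)})$.
\end{lem}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $p$, $\dim\rho$ and $|T|$. Let $A_i$ be the span of the $T_w^{-1}\eta$ for $w\in\cP^i$. If $A_i=W(V)$ for some $V$, then $A_{i+1}=W(V^{(p)})$. So it suffices to find a bounded $i$ for which $A_i$ has this form.

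The dimensions of the $A_i$ are nondecreasing and bounded. They are therefore constant on an interval of any prescribed length, whose position is bounded in terms of that length. For $i$ and $i+j$ in this interval we have $T_wA_{i+j}=A_i$ for all $w\in\cP^j$. By Lemma \ref{lem:span},
\begin{equation}\label{eq:forward}
C_{p^j}(\cL_{d(p^j-1)}\cdot A_{i+j})\subset A_i.
\end{equation}

Let $Y$ be the Galois cover cut out by $\rho$. Its degree and genus are bounded. Let $B_i\subset k(Y)\otimes\rho$ be the $k(Y)$-span of $A_i/\dd x$. Every $v\in k(Y)\otimes\rho$ satisfies
\[
v=\sum_{n=0}^{p-1}x^n\bigl(C_p(x^{p-1-n}v\,\dd x)/\dd x\bigr)^{(p)}.
\]
We apply this to the elements of $\Phi A_{i+1}/\dd x$, and find from \eqref{eq:forward} that $B_{i+1}$ lies in the span of $B_i^{(p)}$. So the dimensions of the $B_i$ are nonincreasing, and we pass to a subinterval $[i,i+j]$, still as long as we wish, on which they are constant.

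Each $B_n$ defines a morphism from $Y$ to a Grassmannian of $k\otimes\rho$. Its degree is bounded, because $B_n$ is spanned by elements of $W(\rho)$. The morphism for $i+j$ is the composite of the morphism for $i$ with the $p^j$-power Frobenius. For large $j$ both are therefore constant. Thus $B_i=k(Y)\otimes V$ for a subrepresentation $V\subset k\otimes\rho$, and $A_i\subset W(V)$.

It remains to prove the opposite inclusion. Choose $\eta_1,\ldots,\eta_n\in A_{i+j}$ giving a basis of $B_{i+j}$. The forms $\Phi\eta_\mu$ define a subsheaf $\cN\simeq\cO(-d-6)^n$ of $\Omega(V^{(p^j)})$ of bounded colength, and \eqref{eq:forward} shows that
\[
C_{p^j}H^0(\cN(dp^j\infty))\subset A_i.
\]
If $t$ is a local parameter on $Y$, then $C_r(t^c\Omega_Y)=\Omega_Y$ for $r>c$. Averaging over the inertia groups, we find a bounded $j_0$ such that $C_{p^{j_0}}$ maps the Frobenius pushforward of $\cN$ onto the sheaf $\Omega(V^{(r)})$, where $r=p^{j-j_0}$. The kernel is a subbundle of bounded degree of a bundle with bounded splitting type, so its own splitting type is bounded. Its twist by $dr\infty$ therefore has no $H^1$ once $j$ exceeds a bound. For such $j$ and any $P\in\cP$, we get
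\[
C_{p^{j_0}}H^0(\cN(dp^j\infty))=W_{dr}(V^{(r)})\supset P^{r-1}W(V^{(r)}).
\]
Applying $C_r$ gives $A_i\supset C_{r,P}W(V^{(r)})=W(V)$.
\end{proof}

Let $T'$ be a second finite set disjoint from $S_0$. We call an isomorphism $\alpha:\Pi_{S_0\cup T}\to\Pi_{S_0\cup T'}$ {\em normalized} if it induces a bijection between the inertia groups which is the identity on $S_0$, and which respects the canonical identification of each inertia group with $\varprojlim\mu_n(k)$. Such an $\alpha$ induces an isomorphism $\Pi_T\to\Pi_{T'}$ and an automorphism of $\Pi_{S_0}$. An element $\sigma\in\Aut(k)$, acting trivially on $x$, transports a representation $\rho$ of $\Pi_T$ to a representation ${}^\sigma\rho$ of $\Pi_{\sigma T}$.

\begin{prop}\label{prop:key}
Let $\alpha$ be normalized, and let $\rho\ne0$ be a semisimple ordinary representation of $\Pi_T$ over $\FF_p$. Put $\rho'=\rho\circ\alpha^{-1}$. Then there is a $\sigma\in\Aut(k/\FF_q)$ such that $k\otimes{}^\sigma\rho$ and $k\otimes\rho'$ have a common irreducible constituent, as representations of $\Pi_{\sigma T\cup T'}$.
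\end{prop}

\begin{proof}
Lemmas \ref{lem:group} and \ref{lem:ordinary} show that $\rho'$ is ordinary. Every character $\chi$ of $\Pi_{S_0}$ is fixed by $\alpha$, since it is determined by its restrictions to the inertia groups. By Lemma \ref{lem:group} and Proposition \ref{prop:rigid}, $\alpha$ also fixes the class of every test representation $\tau$ with sufficiently many rounds. Hence
\begin{equation}\label{eq:equal}
h(\rho\otimes\tau\otimes\chi)=h(\rho'\otimes\tau\otimes\chi).
\end{equation}
Put $n=\dim\rho$. Fix $l$ such that $p^l$ is a power of $q$, and such that Lemma \ref{lem:generate} applies in dimension at most $n^2+n$ with at most $2|T|$ points.

We first compute the left side of \eqref{eq:equal} for a particular $\chi$. Multiply every letter in part (ii) of the test word by $((x-s_1)/(x-b_1))^{q-1}$, and the letter in part (iv) by $((x-s_2)/(x-b_1))^{q-1}$. The resulting operator on $k^m\otimes W(\rho)$ has the form
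\[
\cS\circ\cD_1\circ\cT\circ\cD_2\circ\cT,
\]
where the factors correspond to the five parts. The operators $\cS$ and $\cT=\diag(T_{w_j})$ are bijective. For $\lambda=1,2$, let $N_\lambda\subset W(\rho)$ be the kernel of $C_{q,P}$ for $P=(x-s_\lambda)^2R/(x-b_1)$. By Lemma \ref{lem:ordinary}.(b), $\ev_{s_\lambda}$ maps it isomorphically onto $k\otimes\rho$. We claim that
\[
\ker\cD_\lambda=\im(e_\lambda)\otimes N_\lambda,\qquad\im\cD_\lambda=\ker(e_\lambda\otimes\ev_{s_\lambda}).
\]
For a single modified letter $[\lambda,1]$ this is Lemma \ref{lem:ordinary}, which settles $\lambda=2$. For $\lambda=1$, the letter applied first is $[1,1]$, and every other letter in part (ii) maps $\ker(e_1\otimes\ev_{s_1})$ bijectively to itself. Indeed, for the other copies of $[1,1]$ this is again Lemma \ref{lem:ordinary}. The remaining letters act bijectively, and have the form $(x-s_1)^{q-1}u$ with $u(s_1)=1$, so \eqref{eq:ev} applies.

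Choose bases of $\rho$, $N_1$ and $N_2$. For $w\in\cP^l$, let $\Theta_w$ be the matrix with columns $\ev_{s_2}T_w^{-1}\kappa$, where $\kappa$ runs through the basis of $N_1$. Let $\Xi_w$ be the matrix with columns $\ev_{s_1}\cS^{-1}T_w^{-1}\kappa$, where $\kappa$ runs through the basis of $N_2$. Suppose that $e_1$ and $e_2$ both have rank $r$, and write $e_\lambda=\iota_\lambda\pi_\lambda$ with matrices over $\FF_q$ satisfying $\pi_\lambda\iota_\lambda=1_r$. The stable rank of our operator equals $m\dim W(\rho)-rn$ if and only if
\[
\cT(\im\cD_2)\cap\ker\cD_1=0\quad\text{and}\quad\cT\cS(\im\cD_1)\cap\ker\cD_2=0.
\]
These conditions say that the matrices $\sum_j\pi_2E_{jj}\iota_1\otimes\Theta_{w_j}$ and $\sum_j\pi_1E_{jj}\iota_2\otimes\Xi_{w_j}$ are invertible.

Any two families $(c_w)$ and $(\tilde c_w)$ of size $r$ occur as the coefficients of the $\Theta_w$ and $\Xi_w$ in these sums. To see this, let $\FF_q^m$ be a direct sum of copies of $\FF_q^r$. Take one copy on which $\iota_1=\pi_1=1$, and one on which $\iota_2=\pi_2=1$. For each $w$, take two copies on which all $w_j$ equal $w$, one with $\iota_1=1$ and $\pi_2=c_w$, and one with $\iota_2=1$ and $\pi_1=\tilde c_w$. Let all other components be zero. Define $\Theta',\Xi'$ in the same way from $\rho'$. As $\dim W(\rho)=\dim W(\rho')$, we conclude from \eqref{eq:equal} that
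\begin{equation}\label{eq:tests}
\Delta(c,\Theta)\,\Delta(\tilde c,\Xi)\ne0\iff\Delta(c,\Theta')\,\Delta(\tilde c,\Xi')\ne0
\end{equation}
for all $c,\tilde c$ of equal size.

We next check that these determinants do not vanish identically. Apply Lemma \ref{lem:generate} to $\rho^{\oplus n}$, taking for $\eta$ the basis of $N_1$. The resulting $V\subset(k\otimes\rho)^n=M_n(k)$ contains the invertible matrix $\ev_{s_1}\eta$. The $\Theta_w$ span $\ev_{s_2}W(V^{(p^l)})=V^{(p^l)}$, which then also contains an invertible matrix. So the polynomial $\det\sum_wy^{n_w}\Theta_w$ in $y$ is nonzero for suitable exponents $n_w$. Choose a matrix $A$ over $\FF_q$ none of whose eigenvalues is a root of it. Then $c_w=A^{n_w}$ satisfies $\Delta(c,\Theta)\ne0$. The same argument applies to $\Xi$, since $\cS^{-1}$ merely replaces $V$ by another Frobenius twist.

Taking direct sums, we find $c$ and $\tilde c$ of a common size $r_0$ for which all four determinants in \eqref{eq:tests} are nonzero. If we now use direct sums of this $\tilde c$ in \eqref{eq:tests} and let $c$ vary, we obtain the hypothesis of Lemma \ref{lem:pencil}. Let $\sigma,\phi,\phi',v,v'$ be as in its conclusion. Since our operators are defined over $\FF_q$, the $\sigma(\Theta_w)$ are the matrices attached to ${}^\sigma\rho$. So there are $\eta\in W({}^\sigma\rho)$ and $\eta'\in W(\rho')$ such that
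\[
\phi(\ev_{s_2}T_w^{-1}\eta)=\phi'(\ev_{s_2}T_w^{-1}\eta')\qquad\text{for all }w\in\cP^l,
\]
and these numbers are not all zero.

Finally, apply Lemma \ref{lem:generate} to ${}^\sigma\rho\oplus\rho'$ and $(\eta,\eta')$. Evaluating at $s_2$, we obtain a subrepresentation of $k\otimes({}^\sigma\rho\oplus\rho')$ on which $\phi=\phi'\ne0$. It cannot be the sum of its intersections with the two summands. Hence the summands have a common constituent.
\end{proof}

To obtain enough ordinary representations, we use two results of Raynaud (\cite{ra}, Sections 4.1 and 4.3). Let $Y$ be a smooth projective curve over $k$ of genus $g\ge2$. First, there is a divisor in the Jacobian of $Y$ such that the Frobenius map $H^1(Y,L)\to H^1(Y,L^p)$ is injective for every line bundle $L$ outside it. Second, this divisor contains $O(\ell^{2g-2})$ points of order $\ell$, as the prime $\ell$ tends to infinity.

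\begin{cor}\label{cor:covers}
Let $\alpha$ be normalized. Let $H\subset\Pi_T$ be an open subgroup, corresponding to a cover $Y\to\PP^1$ of genus $g\ge2$ which is branched at every point of $T$. Then the cover corresponding to $\alpha(H)$ is isomorphic to ${}^\sigma Y\to\PP^1$ for some $\sigma\in\Aut(k/\FF_q)$.
\end{cor}

\begin{proof}
Choose an open characteristic subgroup $H_0$ of $\Pi_T$ contained in $H$, and a large prime $\ell$. There are $\ell^{2g}$ characters $\chi:H\to\mu_\ell(k)$ which are unramified on $Y$. For all but $O(\ell^{2g-1})$ of them, no nontrivial power of the associated line bundle lies on Raynaud's divisor. For all but $O(\ell^{2g-2})$ of them, the stabilizer of $\chi|_{H_0}$ in $\Pi_T$ is $H$. This is because the other characters come from one of the finitely many proper subcovers of $Y$, all of which have smaller genus. Choose a nontrivial $\chi$ with both properties.

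Let $H$ act on the field $\FF_p(\mu_\ell)$ through $\chi$, and let $\rho$ be the induced representation of $\Pi_T$ over $\FF_p$. Then $k\otimes\rho$ is a sum of representations $\Ind\chi^{p^i}$. The first property of $\chi$ and Serre duality show that $\rho$ is ordinary. By the second, each $\Ind\chi^{p^i}$ restricts to a sum of distinct characters of $H_0$, whose stabilizers are the conjugates of $H$. In particular it is irreducible. Its branch locus is $T$.

Let $\sigma$ be as in Proposition \ref{prop:key}. Comparing branch loci gives $\sigma T=T'$, so $\sigma$ induces an isomorphism $\sigma_*:\Pi_T\to\Pi_{T'}$, and $\sigma_*(H_0)=\alpha(H_0)$. We restrict the common constituent to this subgroup and compare stabilizers. It follows that $\sigma_*(H)$ is conjugate to $\alpha(H)$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

In this section, we reduce an arbitrary isomorphism to a normalized one, and apply Corollary \ref{cor:covers}. The reduction relies on the following result of Tamagawa (\cite{ta3}, Lemma 5.1, Theorem 5.2 and Proposition 5.3; see also \cite{hyz} and \cite{ya}).

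\begin{thm}\label{thm:tamagawa}
Let $\alpha$ be an isomorphism between the tame fundamental groups of two hyperbolic curves over algebraically closed fields $k_1,k_2$ of characteristic $p$.
\begin{itemize}
\item[(a)] Distinct points of the universal tame cover lying above the punctures have distinct inertia groups, and $\alpha$ induces a bijection between the two sets of inertia groups.
\item[(b)] On each inertia group, the isomorphism $\varprojlim\mu_n(k_1)\to\varprojlim\mu_n(k_2)$ given by $\alpha$ comes from an isomorphism between the algebraic closures of $\FF_p$ in $k_1$ and $k_2$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:isom}]
Let $\alpha:\Pi_{S_1}\to\Pi_{S_2}$ be an isomorphism, and write $u$ for the coordinate on the two lines. By Theorem \ref{thm:tamagawa}.(a), $\alpha$ induces a bijection $S_1\to S_2$. After changing the coordinate on the second line, we may assume that it fixes $0,1,\infty$. The abelianization of $\Pi_{S_i}$ is the quotient of the product of the inertia groups by the diagonal. Therefore the field isomorphism in Theorem \ref{thm:tamagawa}.(b) is the same at all punctures. We embed $k_1$ and $k_2$ in $k$ in such a way that it becomes the identity.

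Let $\Sigma$ be the set of field isomorphisms $\sigma:k_1\to k_2$ with $\sigma S_1=S_2$. We claim that for every open characteristic subgroup $H\subset\Pi_{S_1}$, there is a $\sigma\in\Sigma$ such that $\sigma_*^{-1}\alpha$ induces an inner automorphism of $\Gamma=\Pi_{S_1}/H$.

Let $N\ge2$ be prime to $p$ and divisible by the orders of the inertia groups in $\Gamma$. We may replace $H$ by its intersection with the kernel of the map to $\Pi_{S_1}^{\rm ab}/N$. Then all inertia groups in $\Gamma$ have order $N$, and those above $1$ meet those above $\infty$ trivially. Let $Y$ be the cover corresponding to $H$.

Consider the cover of the $u$-line given by
\[
u=(1-x^{q-1})^N.
\]
Its fiber above $0$ is $S_0$. Let $T$ and $T'$ be the preimages of $S_1\smallsetminus\{0\}$ and $S_2\smallsetminus\{0\}$. The cover is the composite of the cyclic covers $u=y^N$ and $y=1-x^{q-1}$. The first is branched at $0$ and $\infty$, and the second at one point above each of $1$ and $\infty$. This description determines the corresponding subgroup up to conjugacy in terms of inertia groups. So after a conjugation, $\alpha$ restricts to an isomorphism $\Pi_{S_0\cup T}\to\Pi_{S_0\cup T'}$. The induced permutation of $S_0$ commutes with the Galois group $\mu_{q-1}$ of the second cover, so it is given by an element of this group. After a further conjugation, the restriction of $\alpha$ is normalized.

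Let $Y_0$ be the cover corresponding to $H\cap\Pi_{S_0\cup T}$. By Abhyankar's lemma, it is unramified over the $x$-line at $S_0$. Let $z_i$, for $i\in\ZZ/c\ZZ$, be its points above $T$; we have $c\ge3$. Choose distinct large primes $\ell_i$, and for each $i$ a cyclic cover of $Y_0$ of degree $\ell_i$ branched exactly at $z_i$ and $z_{i+1}$. Let $Y_1$ be their compositum, and $H_1\subset H$ the corresponding subgroup. Then $Y_1$ has genus at least $2$. A point of $Y_1$ lies above $z_i$ if and only if its ramification index over the $u$-line is divisible by $\ell_{i-1}\ell_i$.

By Corollary \ref{cor:covers}, the cover corresponding to $\alpha(H_1)$ is isomorphic to ${}^\sigma Y_1$ over the $x$-line for some $\sigma\in\Aut(k)$. The same then holds over the $u$-line. Comparing branch loci gives $\sigma S_1=S_2$, so $\sigma$ restricts to an element of $\Sigma$. For a suitable representative of $\sigma_*$, the automorphism $\beta=\sigma_*^{-1}\alpha$ preserves both $H$ and $H_1$.

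By Theorem \ref{thm:tamagawa}.(a), $\beta$ permutes the points of $Y$ and of $Y_1$ above $S_1$ compatibly, and it preserves ramification indices. It therefore fixes the image in $Y$ of every $z_i$. These images include all points of $Y$ above $1$ and $\infty$. If $z$ is such a point and $\gamma\in\Gamma$, then
\[
\beta(\gamma)z=\beta(\gamma z)=\gamma z.
\]
So $\gamma^{-1}\beta(\gamma)$ lies in the inertia groups above both $1$ and $\infty$, and is trivial. This proves the claim.

The set $\Sigma$ is a torsor under the group of automorphisms of $k_1$ preserving $S_1$. This group is profinite, because $k_1$ is algebraic over the field generated by $S_1$, and it acts continuously on the finite covers. For each $H$, the elements $\sigma$ as in the claim thus form a nonempty closed subset of the compact space $\Sigma$. These subsets decrease with $H$, so some $\sigma$ lies in all of them. The automorphism $\sigma_*^{-1}\alpha$ is then inner modulo every open characteristic subgroup. Since $\Pi_{S_1}$ is finitely generated, these subgroups are cofinal, and $\sigma_*^{-1}\alpha$ is inner.
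\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply the preceding proof to a representative $\alpha$ of an element of $\Out^\sharp(\Pi_S)$, with $k_1=k_2=\bar K$. No change of coordinate is needed, so $\alpha$ is induced by an automorphism $\sigma$ of $\bar K$ preserving $S$. As $\alpha$ preserves each class of inertia groups, $\sigma$ fixes each point of $S$. Hence $\sigma\in G_K$.
\end{proof}

\end{document}
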